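\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Bn}{\mathbb{B}^n}
\newcommand{\Sn}{\mathbb{S}^{n-1}}
\newcommand{\Hn}{\mathbb{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title{The Converse of Beurling's Theorem for\\ Quasiconformal Mappings in Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the converse of Beurling's radial limit theorem for quasiconformal mappings of the ball in every dimension $n\ge3$, and we characterize the boundary interpolation sets of these mappings.
\end{abstract}

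\section{Introduction}

A quasiconformal mapping $f:\Bn\to\R^n$ has a finite radial limit
$$\lim_{r\to1}f(r\omega)$$
for all $\omega\in\Sn$ outside a set of conformal capacity zero; see Section 2 for the definitions. For conformal mappings of the disk this is Beurling's theorem \cite{Be}. For the version in space we refer to \cite{BKR} and \cite{Vu}. It provides the boundary values on which the quasiconformal $H^p$-theory of \cite{Z} and \cite{AK} is built.

In the plane the theorem has a converse. If $E\subset\mathbb S^1$ has capacity zero, then some probability measure $\mu$ on the circle has infinite logarithmic potential on $E$, and the starlike univalent function
$$z\exp\Big(-2\int\log(1-\bar\zeta z)\,d\mu(\zeta)\Big)$$
tends to infinity at each point of $E$. Bishop \cite{Bi} went further and proved that a compact set is an interpolation set for conformal mappings if and only if it has capacity zero.

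For $n\ge3$ there is no such formula, no Riemann mapping theorem and no existence theory for the Beltrami equation. The corresponding question for $n$-superharmonic functions was settled in \cite{Ki}, but a potential does not determine an injective mapping. Quasiconformal mappings onto trees of thin tubes have been constructed over specially chosen Cantor sets, see \cite{V2} and \cite{He}. To our knowledge, it has remained open whether every set of capacity zero is exceptional for some quasiconformal mapping, even for compact sets in dimension three. We show that it is, and we identify the possible sets of poles exactly.

\begin{theorem}\label{main}
Let $n\ge3$ and $E\subset\Sn$. Then the following are equivalent:
\begin{enumerate}
\item $E$ is a $G_\delta$ set of capacity zero.
\item There is a quasiconformal mapping $f:\Bn\to\R^n$ such that
$$\lim_{x\to\omega}|f(x)|=\infty\ \text{ for }\omega\in E,\qquad
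\sup_{0<r<1}|f(r\omega)|<\infty\ \text{ for }\omega\in\Sn\setminus E.$$
\end{enumerate}
\end{theorem}

The same construction extends Bishop's theorem to space.

\begin{theorem}\label{interp}
Let $n\ge3$ and let $E\subset\Sn$ be compact. Then the following are equivalent:
\begin{enumerate}
\item $E$ has capacity zero.
\item Whenever $\Omega\subset\R^n$ is a domain and $g:\overline{\Bn}\to\R^n$ is continuous with $g(\Bn)\subset\Omega$ and $g(E)\subset\partial\Omega$, there is a quasiconformal mapping $f$ of $\Bn$ into $\Omega$ that extends continuously to $\overline{\Bn}$ with $f=g$ on $E$.
\item Some quasiconformal mapping of $\Bn$ has a continuous extension to $\overline{\Bn}$ that is constant on $E$.
\end{enumerate}
\end{theorem}

It also yields bounded mappings without limits.

\begin{theorem}\label{nolimit}
Let $n\ge3$. A set $E\subset\Sn$ has capacity zero if and only if some bounded quasiconformal mapping of $\Bn$ has no limit along any path that ends at a point of $E$.
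\end{theorem}

In all three theorems our mappings satisfy $|Df|\,|(Df)^{-1}|\le4$ almost everywhere, whatever $n$ and $E$ are.

The proof starts from the classical mapping of a half-space onto a cylinder, see \cite{GV}. It lifts a small boundary disk to the top of a tower. A tower of width $w$ that uses $L$ dyadic scales has height comparable to $wL$. We build towers on towers, with widths dictated by a measure whose Wolff potential is infinite on $E$. The difficulty is injectivity. Each point of $E$ passes through infinitely many generations, so we cannot afford to lose a fixed factor per generation, either in width or in dilatation. We avoid the first loss by a nested partition into uniformly star-shaped sets of prescribed volumes. It is related to the planar treemaps of \cite{BSW}, from which we take the device of a marked corner. We avoid the second by carrying each new generation to its place through almost conformal pipes. Here $n\ge3$ allows a general position argument, in the spirit of \cite{KB}.

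\section{Background and Preliminaries}

\subsection{Notation and Quasiconformal Mappings}

Throughout, $n\ge3$ and $m=n-1$. Positive constants $c,C$, and those implicit in $\approx$ and $O(\cdot)$, depend only on $n$. We write $x=(y,t)\in\R^m\times\R$, call $\hgt x=t$ the height of $x$, identify $\R^m$ with $\{t=0\}$, and set $\Hn=\{t<0\}$. A box is an open rectangular box in $\R^m$ with sides parallel to the axes. A box $A$ has diameter $d(A)$ and center $y_A$, and
$$A^-=A\times(-d(A),0).$$

An embedding $f$ of a domain of $\R^n$ into $\R^n$ is quasiconformal if $f\in W^{1,n}_{loc}$ and $|Df|^n\le K\det Df$ almost everywhere, for some $K$; see \cite{V1}. We measure distortion by
$$H(f)=\operatorname{ess\,sup}|Df|\,|(Df)^{-1}|.$$
Then $H(f\circ g)\le H(f)H(g)$. A locally Lipschitz injection with $\det Df>0$ almost everywhere and $H(f)<\infty$ is quasiconformal with $K=H(f)^{n-1}$. All our mappings are of this type.

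\subsection{Capacity and Boxes}

Capacity means the outer $n$-capacity in $\R^n$, as in \cite{HKM}. The class of sets of capacity zero is M\"obius invariant. If $E$ has capacity zero, then there is a finite Borel measure $\mu$ on $\R^n$ with
\begin{equation}\label{wolff}
\int_0^1\mu(B(\xi,r))^{1/m}\,\frac{dr}r=\infty\qquad\text{for every }\xi\in E.
\end{equation}
Indeed, by \cite[Theorem 10.1]{HKM} some $n$-superharmonic function in a neighborhood of $E$ is infinite on $E$. By the upper Wolff potential estimate of \cite{KM}, its Riesz measure satisfies \eqref{wolff}. Multiplication by a positive continuous density makes this measure finite.

We need a discrete form of \eqref{wolff}.

\begin{lemma}\label{boxes}
Let $E\subset\R^m$ have capacity zero. For almost every translate of the unit grid in $\R^m$, the open cubes of the grid cover $E$. Each such cube $Q_0$ carries a measure $\mu$ and is the root of a binary tree $\cD$ of boxes with the following properties.
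\begin{enumerate}
\item[(a)] Each $A\in\cD$ has side ratios at most $3$, and $0<\mu(A)\le1$. It is cut by a hyperplane into two boxes $A',A''\in\cD$ with $\mu(A)=\mu(A')+\mu(A'')$, whose diameters lie between $d(A)/3$ and $(1-c)d(A)$.
\item[(b)] $\mu(\{y\in A:\dist(y,\partial A)\le r\})\le Cr/d(A)$ for $A\in\cD$ and $r>0$.
\item[(c)] $\sum_{\xi\in A\in\cD}\mu(A)^{1/m}=\infty$ for each $\xi\in E\cap Q_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\mu$ as in \eqref{wolff}, project it to $\R^m$, and add a Gaussian measure. This preserves \eqref{wolff}. The maximal function of a finite measure on $\R$ is finite almost everywhere. Hence, for almost every translate, the $r$-neighborhood of any one grid hyperplane has measure at most a constant times $r$. By \eqref{wolff}, such a hyperplane misses $E$. Restrict $\mu$ to $Q_0$ and multiply it by a small number, so that $\mu(Q_0)\le1$ and (b) holds for $Q_0$.

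Given $A$, the weak type inequality for the maximal function provides a hyperplane $Z$, perpendicular to a longest side of $A$ and meeting its middle third, with
\begin{equation}\label{slab}
\mu(\{y\in A:\dist(y,Z)\le r\})\le C\mu(A)\,r/d(A),\qquad r>0.
\end{equation}
We cut along $Z$ and repeat. This gives (a). Every face of a box lies in a face of $Q_0$ or in the cut of a larger box, and so (b) holds.

Let $\xi\in E\cap A$ and $\eta>0$. Put
$$I_A=\int_{\eta<r<d(A)}\mu(A\cap B(\xi,r))^{1/m}\,\frac{dr}r .$$
Then $I_A\to\infty$ as $\eta\to0$, so $\xi\notin Z$ by \eqref{slab}. Say $\xi\in A'$. The points of $(A\setminus A')\cap B(\xi,r)$ lie within distance $r$ of $Z$. Thus \eqref{slab} gives $I_A\le I_{A'}+C\mu(A)^{1/m}$. By iterating until the diameter is less than $\eta$, we get $I_{Q_0}\le C\sum_{A\ni\xi}\mu(A)^{1/m}$. Now (c) follows as $\eta\to0$.
\end{proof}

\subsection{Star-Shaped Partitions}

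We call an open set $S\subset\R^m$ a \emph{cell of size $w$ and center $z$} if $S\subset B(z,Cw)$ and $S$ is star-shaped with respect to every point of $B(z,cw)$. Write $S^\lambda=z+\lambda(S-z)$. For $\lambda<\lambda'$, the $c(\lambda'-\lambda)w$-neighborhood of $S^\lambda$ lies in $S^{\lambda'}$. The boundary of a cell is a radial Lipschitz graph. Since $m\ge2$, any two points of $\partial S$ can be joined in $\partial S$ by a path of length at most $Cw$.

\begin{lemma}\label{cells}
Consider a rooted tree in which each vertex $v$ has finitely many children and a weight $\nu(v)>0$. Suppose that the weights of the children of $v$ add up to $\nu(v)$ and are at most $\frac23\nu(v)$. Then there are cells $S_v$ of size $\nu(v)^{1/m}$ such that the cells of the children of $v$ are disjoint subsets of $S_v$.
\end{lemma}

\begin{proof}
Let $\tau=32^{-m}$. A \emph{task} consists of a box $R$, a corner $o$ of $R$, a nonempty set $\cL$ of siblings, and a number $0\le p\le|R|/2$, with $|R|=\nu(\cL)+p$. Its purpose is to reserve a box $N\subset R$ of volume $p$ at the corner $o$, and to place the cells of $\cL$ in $R\setminus\overline N$. If $p=0$, then $N=\emptyset$. We begin with a cube, the root and $p=0$. In each of the following cases we cut $R$ perpendicularly to a longest side.

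(i) Suppose that $p\ge|R|/8$. Cut off a box of volume $p$ at $o$. This is $N$. The other piece receives $\cL$ and the number $0$.

(ii) Suppose that $p<|R|/8$ and $\nu(\cL\setminus\{v\})\ge\tau|R|$ for all $v\in\cL$. Then $\cL$ splits into two sets of weight at least $\tau|R|$: take a single vertex of at least this weight if there is one, and otherwise collect vertices until the weight is reached. The piece at $o$ receives the heavier set and $p$. The other piece receives the lighter set and $0$.

(iii) Suppose that $p<|R|/8$ and $p':=\nu(\cL\setminus\{v\})<\tau|R|$ for some $v\in\cL$. Split the children of $v$ into sets $\cL_1,\cL_2$ of weight at least $\nu(v)/3\ge|R|/4$. The piece $R_1$ at $o$ receives $\cL_1$ and $p$. The other piece $R_2$ receives $\cL_2$, $p'$ and the corner $o'$, where $[o,o']$ is the edge of $R$ that crosses the cut. Let $N_1,N_2$ be the boxes reserved by these two tasks. We set
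$$N=N_1,\qquad S_v=R\setminus(\overline{N_1}\cup\overline{N_2}).$$
If $p'>0$, then $N_2$ receives $\cL\setminus\{v\}$ and $0$.

Each piece has at least the fraction $\tau$ of the volume. Hence all side ratios are at most $1/\tau$. Also, a positive number $p$ reaches case (i) after finitely many cuts, so the reserved boxes are well defined. A set of siblings is split in cases (ii) and (iii), and (i) does not occur twice in a row. Thus every vertex gets a set $S_v$. The inclusions and the disjointness follow from the construction.

It remains to check that $S_v$ in (iii) is a cell. Here $|R|\approx\nu(v)$. Choose coordinates with $R=\prod(0,a_i)$, $o=0$ and $o'=a_1e_1$. Then
$$N_1=\prod_{i\ge1}(0,b_i),\qquad N_2=(a_1-b_1',a_1)\times\prod_{i\ge2}(0,b_i'),$$
if these are nonempty. For $i\ge2$, each of $b_i,b_i'$ either equals $a_i$ or is at most $(1-\tau)a_i$.

If $p'>0$, then the first side of $R_2$, whose length is at least $a_1/4$, is cut on the way to $N_2$. Indeed, the piece that carries $p'$ keeps at least $1/8$ of the volume at every cut. If the first side were never cut, then another side would be cut only while its length is at least $a_1/4$. Each side of $N_2$ would then be at least $1/32$ of the corresponding side of $R$, contrary to $p'<\tau|R|$.

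Thus, in all cases, the first side of $R_2$ contains an interval $I$ of length $\tau a_1/4$ that misses the projection of $N_2$. Let $z\in I\times\prod_{i\ge2}((1-\tau)a_i,a_i)$ and $y\in S_v$. Since $y\notin\overline{N_1}$, we have $y_i>b_i$ for some $i$. Then also $z_i>b_i$, so $[y,z]$ misses $\overline{N_1}$. The same argument applies to $N_2$.
\end{proof}

\subsection{Tapers and Pipes}

Let $z\in\R^m$ and let $\sigma$ be a positive Lipschitz function on an interval that contains $0$. The \emph{taper} with center $z$ and profile $\sigma$ is the injective mapping
$$(y,t)\mapsto(z+\sigma(u)(y-z),\,u),\qquad t=\int_0^u\frac{dv}{\sigma(v)}.$$
Its derivative is $\sigma(u)(I+X)$ with $|X|=|\sigma'(u)|\,|y-z|$.

Let $\Gamma$ be a $C^{1,1}$ arc parametrized by arc length. Let $\mathcal O(u)\in SO(n)$ and $r(u)>0$ be locally Lipschitz, with $\mathcal O(u)e_n=\Gamma'(u)$. The associated \emph{pipe} is
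\begin{equation}\label{pipe}
(y,t)\mapsto\Gamma(u)+r(u)\mathcal O(u)y,\qquad |y|\le1,\quad t=\int_0^u\frac{dv}{r(v)}.
\end{equation}
Its derivative is $r(u)(\mathcal O(u)+X)$ with $|X|\le|r'|+r|\mathcal O'|$.

The next lemma replaces paths of bounded overlap by disjoint pipes.

\begin{lemma}\label{wiring}
There are constants $\eps_0,C_0$ with the following property. Let $0<\eps<\eps_0$, $N\ge1/\eps$ and $\Lambda\ge1$. Let $\Omega\subset\R^n$ be open and let $\rho:\R^n\to(0,\infty)$ be $\eps$-Lipschitz. For finitely many $i$, let $p_i^\pm\notin\Omega$ and $\mathcal O_i^\pm\in SO(n)$, and put $v_i^\pm=\mp\mathcal O_i^\pm e_n$. Assume the following.
\begin{enumerate}
\item[(a)] For each pair $(p,v)=(p_i^\pm,v_i^\pm)$, the other endpoints are at distance at least $\rho(p)$ from $p$, and $\{x\in B(p,10\rho(p)):(x-p)\cdot v>0\}\subset\Omega$.
\item[(b)] A path $\gamma_i$ joins the two points $p_i^\pm+3\rho(p_i^\pm)v_i^\pm$, with $\int_{\gamma_i}ds/\rho\le\Lambda$ and $B(x,\rho(x))\subset\Omega$ for $x\in\gamma_i$.
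\item[(c)] Every ball $B(x,\rho(x))$ meets at most $N$ of the paths.
\end{enumerate}
Then for each $T\ge N^{C_0}\Lambda$ there are injective pipes $\Pi_i$ on $\{|y|\le1\}\times[0,T]$, with disjoint images and $H(\Pi_i)\le1+C\eps$, such that
$$\Pi_i(y,0)=p_i^-+\eps^2\rho(p_i^-)\mathcal O_i^-y,\qquad
\Pi_i(y,T)=p_i^++\eps^2\rho(p_i^+)\mathcal O_i^+y.$$
For $0<t<T$, the point $\Pi_i(y,t)$ lies in $\Omega$, within distance $4\rho$ of $\gamma_i$.
\end{lemma}

\begin{proof}
The function $\rho$ is almost constant on balls of radius $10\rho$, so we omit its argument. Let $\eta=1/100$ and fix a maximal $\eta\rho$-separated set in $\R^n$. Follow $\gamma_i$ by a chain of at most $C\Lambda$ points of this set, each within $2\eta\rho$ of $\gamma_i$, with steps at most $5\eta\rho$. Erase loops, so that no point occurs twice in a chain. At both ends attach the straight chain $p+j\eta\rho(p)v$, $0\le j\le300$. We treat all vertices of all chains as distinct. By (a) and (c), a ball of radius $2\rho$ contains at most $CN$ of them.

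Keep the vertices with $j=0,1$ fixed. Move the others one at a time, each by at most $\eta^2\rho$. Choose the new position at distance at least $N^{-4}\rho$ from the affine hull of any three or fewer previously moved vertices that lie within distance $\rho$. Since $n\ge3$, the excluded positions have relative volume at most $CN^3N^{-4}<1$, so the choice is possible.

Any $k+1\le4$ moved vertices within $\rho/2$ of each other now span a simplex of $k$-volume at least $c(N^{-4}\rho)^k$. Hence, among the edges with moved endpoints, all lengths and all distances between nonadjacent edges are at least $N^{-C}\rho$. The angles between adjacent edges are at least $N^{-C}$. The same bounds hold for the two edges nearest to an endpoint $p$. Indeed, these lie in $B(p,3\eta\rho)$, and their own attached chain is almost straight. All remaining edges stay at distance at least $\rho/3$ from $p$, by (a), (b) and $p\notin\Omega$.

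Round the corners by small circular arcs. After increasing the exponent, we obtain arcs $\Gamma_i$ of curvature at most $N^C/\rho$, whose normal disks of radius $N^{-C}\rho$ are pairwise disjoint and, except at the endpoints, lie in $\Omega$. Transport $\mathcal O_i^-$ along $\Gamma_i$. Since $SO(m)$ is connected, a twist along one interior edge makes the frame end at $\mathcal O_i^+$. We have $|\mathcal O'|\le N^C/\rho$, and $\mathcal O$ is constant within distance $\eta\rho/2$ of the ends.

If $\Gamma_i$ has length $l$, use \eqref{pipe} with
$$r(u)=\max\{\theta\rho(\Gamma_i(u)),\ \eps^2\rho(p_i^-)-\eps u,\ \eps^2\rho(p_i^+)-\eps(l-u)\}.$$
The last two terms matter only within distance $\eps\rho$ of the ends. For $\theta\le N^{-C}$ with $C$ large, the pipes have all the required properties except for the value of $T$. The number $\int_0^ldu/r$ is continuous in $\theta$, is at most $C\Lambda/\theta$, and tends to infinity as $\theta\to0$. We choose $\theta=\theta_i$ so that it equals $T$.
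\end{proof}

\section{Proof of Theorem \ref{main}}

Let $E\subset\R^m$ have capacity zero, and let $G_0\supset G_1\supset\cdots$ be open subsets of $\R^m$ that contain $E$. Fix $Q_0$, $\mu$ and $\cD$ as in Lemma \ref{boxes}.

We first select a tree of boxes from $\cD$, called \emph{nodes}. Each node $Q$ gets a width $w_Q$ and a level $\Sigma_Q$. The root is $Q_0$. Its level is $0$ and its width is a small constant $w_0=w_0(n)$. All widths will be at most $w_0$, and all estimates below are understood for sufficiently small $w_0$.

Let $Q$ be a node, and write
$$w=w_Q,\qquad \eps=\eps_Q=(\log w)^{-2}.$$
Call a box $A\in\cD$ with $A\subset Q$ \emph{heavy} if $\mu(A)>\mu(Q)/2$. The heavy boxes form a decreasing chain. We call $Q$ \emph{active} if
\begin{equation}\label{active}
\mu(Q)\ge w^{m+2}\quad\text{and}\quad\{y:\dist(y,Q)\le d(Q)\}\subset G_{\lfloor\Sigma_Q\rfloor}.
\end{equation}
If $Q$ is active, let $A$ be the first heavy box with $d(A)\le e^{-1/w}d(Q)$, or the last heavy box if there is no such box. If $Q$ is not active, let $A=Q$. Put
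$$a=y_A,\quad r_0=w^{m+3}d(Q),\quad L=\max\Big\{\eps^{-2},\log\frac{r_0}{d(A)}\Big\},\quad r_1=e^{-L-4}r_0.$$
We have $d(A)\le C\dist(a,\partial Q)$. So, for an active node, Lemma \ref{boxes}(b) gives $w^{m+2}\le C\dist(a,\partial Q)/d(Q)$. In both cases it follows that
\begin{equation}\label{radii}
B(a,10r_0)\cap\R^m\subset Q,\qquad 0<\log\frac{d(A)}{r_1}\le C\eps^{-2},\qquad \log\frac{d(Q)}{r_1}\le\frac Cw .
\end{equation}

Let $\delta(y)=|y-a|+r_1$. The \emph{children} of $Q$ are the maximal boxes $P\in\cD$ with $P\subset Q$ and $d(P)\le\eps^2\inf_P\delta$. They satisfy $d(P)\approx\eps^2\delta(y_P)$. No child contains $A$, so each child is either contained in $A$ or disjoint from it. A volume comparison gives
\begin{equation}\label{count}
\#\{P:\ r\le\delta(y_P)\le2r\}\le C\eps^{-2m},\qquad r>0.
\end{equation}
Hence the number $M$ of children is at most $C\eps^{-2m}/w$. We set
$$\ell_P=\log\frac{d(Q)}{d(P)},\qquad\Sigma_P=\Sigma_Q+w\ell_P.$$
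By \eqref{radii},
\begin{equation}\label{step}
w\ell_P\le C,\qquad\text{and}\qquad \ell_P\le C\eps^{-2}\ \text{ if $Q$ is not active.}
\end{equation}
Choose the widths of the children so that $\sum_Pw_P^m=w^m$ and
\begin{equation}\label{widths}
(1-\eps)\min\Big\{\frac{\mu(P)}{\mu(Q)},\frac12\Big\}+\frac\eps M\le\frac{w_P^m}{w^m}\le\frac23 .
\end{equation}
This is possible because $M\ge2$ and the lower bounds add up to at most $1$. Since $m\ge2$,
\begin{equation}\label{minwidth}
w_P\ge\eps^3w^{3/2}\qquad\text{and}\qquad w_P^m\ge w^{m+2}.
\end{equation}
The widths decay geometrically. Thus $\sum\eps_Q$ and $\sum w_Q^{1/4}$, taken along any chain of nodes, are as small as we wish when $w_0$ is small.

\begin{lemma}\label{diverge}
Each $\xi\in E\cap Q_0$ lies in an infinite chain of nodes $Q_0\supset Q_1\supset\cdots$, and $\Sigma_{Q_k}\to\infty$.
\end{lemma}

\begin{proof}
The chain exists by Lemma \ref{boxes}(c). Write $w_k=w_{Q_k}$, $\ell_k=\ell_{Q_{k+1}}$ and $\kappa_k=\mu(Q_k)/w_k^m$. Suppose that $\sum w_k\ell_k<\infty$. Then the second condition in \eqref{active} holds for all large $k$. Consider such a $k$.

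If $Q_k$ is not active, then $\kappa_{k+1}\le1$ by \eqref{minwidth}. If $Q_k$ is active and $Q_{k+1}$ is heavy, then $A$ was not the last heavy box, and so $w_k\ell_k\ge1$. This happens only finitely often. In the remaining case, \eqref{widths} gives $\kappa_{k+1}\le\kappa_k/(1-\eps_{Q_k})$. Therefore $\sup_k\kappa_k<\infty$.

At most $C\ell_k$ boxes of $\cD$ lie between $Q_k$ and $Q_{k+1}$. Hence
$$\sum_{\xi\in A'\in\cD}\mu(A')^{1/m}\le C\sum_k\kappa_k^{1/m}w_k\ell_k<\infty,$$
contrary to Lemma \ref{boxes}(c).
\end{proof}

Next we allot space to the nodes. By \eqref{widths}, the weights $w_P^m$ of the children contained in $A$ add up to at least $w^m/3$. If one of these children has weight at least $w^m/6$, let $\cG$ consist of that child. Otherwise let $\cG$ be a family of them with total weight between $w^m/3$ and $w^m/2$, and insert $\cG$ as an extra vertex between $Q$ and its members. Do this for every node, and apply Lemma \ref{cells} to the resulting tree.

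We obtain cells $S_Q$ of size $w_Q$ and center $z_Q$. For each $Q$ we also obtain a cell $S_*\subset S_Q$ that contains $S_P$ for $P\in\cG$ and misses the cells of the other children. It is star-shaped with respect to a ball $B(z_*,10r_*)$, where $r_*=cw$. The tower of $Q$ will stand over this ball.

Fix a constant $C_1$ so large that the homothetic copy $\widehat Q$ of $Q$ with center $z_Q$ and diameter $C_1w_Q$ always contains $S_Q$. Let $J_Q$ be the map $x\mapsto\lambda x+y_0$ of $\R^n$, with $\lambda>0$ and $y_0\in\R^m$, that takes $Q$ onto $\widehat Q$. Everything that we build on $Q$ will lie in the domain
$$U_Q=\big(\widehat Q\times(-C_1w,\,w\eps^{-2})\big)\cup\big(S_Q\times(0,\infty)\big).$$

In the next two lemmas we fix $Q$ and use $J_Q$ to identify it with $\widehat Q$. The children and the quantities $a,r_0,r_1,\delta$ are rescaled accordingly. Put
$$V=\{(y,t):y\in Q,\ -d(Q)<t<\delta(y)/100\},\qquad\rho_0(x)=\min\{|x-a|+r_0,\,w\}.$$
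We call the vertical line through $z_*$ the axis. The first lemma constructs a tower that is almost conformal along $\R^m$.

\begin{lemma}\label{tower}
There are a quasiconformal embedding $b:V\to U_Q$ with $H(b)\le C$, and a number $R_*\approx w$, with the following properties.
\begin{enumerate}
\item[(a)] $b$ is the identity outside $B(a,r_0)$, $\hgt b\le C$, and $H(b|Q^-)\le3+C\eps$.
\item[(b)] On the part of $V$ where $|t|<\delta(y)/100$, the norm $|Db|$ varies by a bounded factor on balls of radius $c\delta$, and
$$c\eps\rho_0(b(x))\le|Db(x)|\delta(y)\le C\rho_0(b(x)),\qquad
\hgt b(x)=R_*\log\frac{d(Q)}{\delta(y)}+O(w\eps^{-2}).$$
\item[(c)] For each child $P$ there are $\lambda_P>0$ and $\mathcal O_P\in SO(n)$ such that $|Db-\lambda_P\mathcal O_P|\le C\eps\lambda_P$ almost everywhere on $P\times(-d(P),2d(P)/\eps)$.
\item[(d)] If $\hgt b(x)\ge Cw/\eps$, then $b(x)$ is within distance $2r_*$ of the axis, and within $(1+C\eps)R_*$ if also $t\le\eps\delta(y)$. If $t=\delta(y)/200$ and
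\begin{equation}\label{straight}
\tfrac12\eps^{-2}\le\log(r_0/|x-a|)\le L+1,
\end{equation}
then $\hgt b(x)\ge cw\eps^{-2}$, and $b(x)$ is at distance at least $(1+c)R_*$ from the axis.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $x-a=r_0e^{-s}(\omega',\omega_n)$ with $(\omega',\omega_n)\in\Sn$. Put $\xi=\omega'/(1-\omega_n)$ and $q=|\xi|$. Then $\Hn=\{q<1\}$, and $V\subset\{q<6/5\}\cup B(a,r_1/2)$.

Let $k(s)$ equal $1$ outside $[0,L+4]$, equal $0$ on $[2,L+2]$, and be linear on the two remaining intervals. Define $R(s)$ and $h(s)$ by
$$R'=-\frac{2k}{1+k^2}R,\qquad h'=\frac{1-k^2}{1+k^2}R,\qquad R(0)=1,\quad h(0)=0.$$
Then $e^{-4}\le R\le1$ on $[0,L+4]$. Set
$$\zeta(q,s)=ih+R\,\frac{q-ik}{1-ikq}
=\frac{R(1+k^2)q}{1+k^2q^2}+i\Big(h-\frac{Rk(1-q^2)}{1+k^2q^2}\Big)$$
and
$$\beta(x)=a+r_0\Big(\frac{\operatorname{Re}\zeta}q\,\xi,\ \operatorname{Im}\zeta\Big).$$
The mapping $\beta$ is the identity for $s\le0$ and a similarity for $s\ge L+4$, that is, on $B(a,r_1)$. For $2\le s\le L+2$ it equals $a+r_0(R(2)\xi,h(s))$. Differentiation gives
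$$\zeta_q=\frac{R(1+k^2)}{(1-ikq)^2},\qquad\zeta_s=i\chi\zeta_q,\qquad
\chi=\frac{1+k^2q^2-k'(1-q^2)}{1+k^2}.$$
Since $|k'|\le\frac12$, we have $\frac14\le\chi\le\frac32$ for $q\le6/5$.

We check injectivity. Along a segment with direction $(q_1,s_1)$ in the strip $0\le q\le6/5$, the derivative of $\zeta$ is $\zeta_q(q_1+i\chi s_1)$. The argument of the first factor lies in $[0,2\pi/3]$, and that of the second varies by less than $\pi/3$. The derivative therefore stays in an open half-plane. So $\beta$ is injective on $\{q<6/5\}$. The remaining points of $B(a,r_1/2)$ are mapped to height at least $r_0h(L+4)$, and within $r_0R(L+4)/2$ of the vertical line through $a$. No point with $s<L+4$ and $q<6/5$ has such an image, because $\operatorname{Im}\zeta\le h(s)<h(L+4)$ for $q\le1$, and $\operatorname{Re}\zeta\ge R(s)/q$ for $q\ge1$. Thus $\beta$ is injective on $V$.

Notice that $\operatorname{Re}\zeta/q=|\zeta_q|$. The identity corresponds to $k\equiv1$, for which $\chi$ equals $\chi_0=(1+q^2)/2$. Hence $D\beta$ is a stretching by $\chi/\chi_0$ in the direction of $x-a$, followed by a conformal linear map. The latter has norm comparable to $R(s)e^s$, and its logarithmic derivative with respect to $(\xi,s)$ is bounded. The ratio $\chi/\chi_0$ is monotone in $q$. It equals $1$ at $q=1$, and $2(1-k')/(1+k^2)\in[\frac12,3]$ at $q=0$. So $H(\beta|\Hn)\le3$, and $\chi/\chi_0=1+O(|q-1|)$.

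We now widen the tower and move it over $z_*$. Define $z$ by $z+(r_*/r_0)(a-z)=z_*$. Then $|z-a|\le Cr_0$. Let $\Phi$ be the taper with center $z$ and profile
$$\sigma(u)=\min\{1+\eps(u/r_0-3)_+,\ r_*/r_0\}.$$
Put $b=\Phi\circ\beta$ on $V\cap B(a,r_0)$, and $b(x)=x$ elsewhere.

Since $\operatorname{Re}\zeta\le R\max\{1,q\}$, the set $\beta(V\cap B(a,r_0))$ lies in $\{|y-a|\le\frac65r_0\}$. There $D\Phi=\sigma(I+O(\eps))$. A point moved by $\Phi$ goes to a point $(y,u)$ with $u>3r_0$ and $|y-a|\le\frac65r_0+C\eps u$. Such a point is not in $V$, so $b$ is injective. The horizontal sections of $\Phi(\{|y-a|<10r_0\})$ lie in the convex hull of the disks $B(a,10r_0)$ and $B(z_*,10r_*)$, hence in $Q$. They equal the second disk above height $Cw/\eps$. Thus $b(V)\subset U_Q$.

Because $\log(r_*/r_0)\le C\eps^{-1/2}$, the widening is complete when $s\ge C\eps^{-3/2}$. From there until $s=L+2$ we have
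$$b(x)=(z_*+R_*\xi,\ R_*s+t_0),\qquad R_*=r_*R(2),\quad|t_0|\le Cw\eps^{-3/2}.$$
This formula, the bound on $\operatorname{Re}\zeta$ and \eqref{radii} give (a), (d) and the height formula in (b). Near $\R^m$, the product $|Db|\delta$ is comparable to $|x-a|$ outside $B(a,r_0)$, and to $r_0\sigma(\hgt b(x))$ inside. This gives the rest of (b). Finally, the set in (c) has diameter $O(\eps\delta(y_P))$. Either it lies in $B(a,r_1)$, or on it $q=1+O(\eps)$ and $(\xi,s)$ varies by $O(\eps)$. Hence (c) follows from the descriptions of $D\beta$ and $D\Phi$.
\end{proof}

The second lemma attaches the domains $U_P$ of the children to the tower.

\begin{lemma}\label{attach}
For the children $P$ of $Q$ there are quasiconformal embeddings $\Psi_P:U_P\to U_Q$ with the following properties.
\begin{enumerate}
\item[(a)] $\Psi_P\circ J_P=b$ on $P^-$. The sets $\Psi_P(U_P\cap\{t\ge0\})$ are disjoint from each other and from $b(Q^-)$.
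\item[(b)] $H(\Psi_P)\le1+C\eps$, and for large $t$,
$$\Psi_P(y,t)=(z_P+(1-\eps)(y-z_P),\ (1-\eps)t+\mathrm{const}).$$
\item[(c)] For all $(y,t)\in U_P$,
$$(1-\eps)t+cw\ell_P-w^{1/4}\le\hgt\Psi_P(y,t)\le t_++Cw\ell_P+w^{1/4}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
The upper part of $U_P$ will pass through a horn, a pipe and a column. Put
$$\rho=\eps^5w^{1/2}\rho_0,\qquad h_P=R_*\log(d(Q)/\delta(y_P)),\qquad t_*=\sup_V\hgt b.$$
By \eqref{minwidth}, $\rho\le\eps^2w_P$ for every child $P$.

\textbf{Step 1: horns.} Let $x_P=(y_P,d(P)/\eps)$ and $p_P^-=b(x_P)$. Choose $c$ so that $B(x_P,3cd(P))\subset P\times\R$. On $B(x_P,2cd(P))$, use a cutoff function to interpolate between $b$ and the similarity $x\mapsto p_P^-+\lambda_P\mathcal O_P(x-x_P)$, so that the new mapping is this similarity on $B(x_P,cd(P))$. By Lemma \ref{tower}(c), its derivative is still $\lambda_P(\mathcal O_P+O(\eps))$. It is therefore injective on the closed ball. It has the same boundary values there as $b$, and hence the same image. We keep the name $b$. Nothing has changed on $Q^-$, and the estimates of Lemma \ref{tower}(b)--(d) persist.

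Define $\sigma_P$ by $\lambda_P\sigma_Pd(P)=\eps^2\rho(p_P^-)$. Lemma \ref{tower}(b) shows that $w\le\sigma_P\le\eps$. Consider the taper with center $y_P$ whose profile decreases linearly from $1$ to $\sigma_P$ on $[0,d(P)/\eps]$. It maps a prism over $P$, of height at most $C\eps^{-2}d(P)$, onto a truncated cone $K_P\subset P\times[0,d(P)/\eps]$. The horn of $P$ is $b(K_P)$. Notice that $t\le\eps\delta(y)$ on $K_P$.

\textbf{Step 2: paths and columns.} Start at $x_P$ and move vertically to the graph $t=\delta(y)/200$. Then move on this graph, along a ray from $a$, until \eqref{straight} holds. Our path begins with the image of this curve under $b$. It continues horizontally away from the axis, up to distance $5r_*$ from it. We then distinguish two cases.

If $P\in\cG$, go vertically to height $t_*+w$. Then go horizontally to the point over $z_*$, and on to the point over $z_P$.

If $P\notin\cG$, go horizontally to the point over $z_Q$, and on to the point over $z_P$. On the way, avoid the disk $B(z_*,5r_*)$ and the sets $S_{P'}^{1-\eps/2}$ for the children $P'\notin\cG\cup\{P\}$. To do so, replace the part between the first and the last contact with such a set by a path on its boundary. These sets have disjoint closures. By a volume comparison, the two segments meet at most $Cw/r$ cells with size in $[r,2r]$. In view of \eqref{minwidth}, the detours have total length at most $Cw\log(1/w)$.

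In both cases, finish by going up a distance $w$, to a point $p_P^+=(z_P,t_P)$. The column of $P$ is $S_P^{1-\eps}\times[t_P,\infty)$. The columns are disjoint subsets of $U_Q$. They miss $b(V)$: those of $\cG$ start above it, and the others miss it by Lemma \ref{tower}(d), since their cells miss $S_*$.

\textbf{Step 3: pipes.} Let $\Omega$ be $U_Q$ minus the closures of $b(Q^-)$, of the horns and of the columns. Remove a segment of length $3\rho(p_P^\pm)$ from each end of the path of $P$, and call the rest $\gamma_P$. We verify the assumptions of Lemma \ref{wiring} with $\mathcal O_P^-=\mathcal O_P$ and $\mathcal O_P^+=I$.

The ball $b(B(x_P,cd(P)))$ has radius at least $c\eps^3\rho_0(p_P^-)$. It contains no other endpoint, and its half beyond the horn lies in $\Omega$. The ball $B(p_P^+,cw_P)$ contains no other endpoint, and its lower half lies in $\Omega$. This gives assumption (a), and the required distance from $\partial\Omega$ near the ends of $\gamma_P$.

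Consider the first part of $\gamma_P$, before $b$ is applied and away from $x_P$. Each of its points is the center of a ball of radius $c\eps^2\delta$ that lies in $V\cap\{t>0\}$ and misses all the cones $K_{P'}$. For the distance to $\partial Q$, use here that $\dist(\cdot,\partial Q)$ is concave and $\delta$ is linear on $[a,y_P]$. By Lemma \ref{tower}(b), the corresponding point of $\gamma_P$ has distance at least $c\eps^3\rho_0$ from $\partial\Omega$. On the segment leading away from the axis, and on the ascent to height $t_*+w$, this distance is at least $cw$ by Lemma \ref{tower}(d). On the remaining horizontal parts it is at least $c\eps\min_{P'}w_{P'}$, since $S_Q$, $S_*$ and the sets $S_{P'}$ are cells. All these bounds exceed $\rho$.

By \eqref{radii}, $t_*=h_P+O(w\eps^{-2})$ for $P\in\cG$, because such a $P$ lies in $A$. Together with Lemma \ref{tower}(b) and Step 2, this gives for every child
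\begin{equation}\label{pathbounds}
\int_{\gamma_P}\frac{ds}{\rho_0}\le C\eps^{-2},\qquad\text{and}\qquad\hgt x=h_P+O(w\eps^{-2})\ \text{ on }\gamma_P.
\end{equation}
So (b) holds with $\Lambda=\eps^{-8}w^{-1/2}$. By \eqref{count} and the second estimate in \eqref{pathbounds}, (c) holds with $N=\eps^{-2m-3}$. Since $1/\eps$ is only a power of $\log(1/w)$, we may take $T=w^{-2/3}$. Let $\Pi_P$ be the resulting pipes.

\textbf{Step 4: the embeddings.} For $t\le0$ let $\Psi_P=b\circ J_P^{-1}$. On the next interval of heights, let $\Psi_P$ be $J_P^{-1}$ followed by the taper of Step 1 and then by $b$. This interval is $[0,t_1]$, with $t_1\le C\eps^{-2}w_P$. Continue with
$$\Psi_P(y,t)=\Pi_P\Big(\frac{y-z_P}{C_1w_P},\frac{t-t_1}{C_1w_P}\Big),\qquad t_1\le t\le t_2:=t_1+C_1w_PT.$$
The two definitions agree at $t_1$ by the choice of $\sigma_P$.

By \eqref{minwidth}, $\eps_P\approx\eps$. Hence $t_2>w_P\eps_P^{-2}$, and from height $t_2$ on the section of $U_P$ is $S_P$. At this height,
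$$\Psi_P(y,t_2)=(z_P+\sigma_P'(y-z_P),\,t_P),\qquad w\le\sigma_P'\le\eps .$$
Continue with a vertical translate of the taper with center $z_P$ whose profile increases from $\sigma_P'$ to $1-\eps$ with slope $\eps/w_P$, and then stays constant. Since $S_P$ is star-shaped, the image lies in the column of $P$. The profile is constant from a height $t_3\le t_2+C\eps^{-2}w_P\le Cw^{1/3}$ on.

The horns, the interiors of the pipes, the columns and $b(Q^-)$ are mutually disjoint. Thus $\Psi_P$ is injective, and (a) and (b) hold. By \eqref{pathbounds} and Lemma \ref{tower}(b),
$$\hgt\Psi_P(y,t)=h_P+(1-\eps)(t-t_3)_++O(w\eps^{-2}).$$
Since $h_P=R_*\ell_P+O(w\log(1/\eps))$, this gives (c).
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main}]
If (2) holds, then $E=\bigcap_j\{\omega:\sup_r|f(r\omega)|>j\}$ is a $G_\delta$ set. It has capacity zero by Beurling's theorem.

Assume (1). We may suppose that $E\ne\emptyset$. Map $\Bn$ onto $\Hn$ by a sense-preserving M\"obius transformation that sends a point of $E$ to $\infty$. The rest of $E$ becomes a subset of $\R^m$, again denoted by $E$. Choose the sets $G_j$ with $E=\bigcap G_j$, and carry out the above construction in each cube $Q_0$ of the grid.

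For a node $Q$, let $b_Q=b\circ J_Q$, where $b$ is its tower. Define mappings $F_Q^k:Q^-\to U_Q$ by $F_Q^0=J_Q$ and
\begin{equation}\label{recursion}
F_Q^{k+1}=\begin{cases}\Psi_P\circ F_P^k&\text{on $P^-$, for each child $P$ of $Q$},\\ b_Q&\text{on the rest of $Q^-$.}\end{cases}
\end{equation}
By induction and Lemma \ref{attach}(a), $F_Q^k$ is injective and locally Lipschitz. It extends continuously to $Q\times(-d(Q),0]$ with values in $U_Q$, and it equals $J_Q$ outside a compact subset of this set. Almost everywhere it is locally a composition of at most one tower with mappings $\Psi_P$ along a chain of nodes. Hence $H(F_Q^k)\le7/2$ if $w_0$ is small.

The mappings $F_Q^k$ and $F_Q^{k+1}$ differ only under nodes $k$ generations below $Q$. The sequence is therefore locally eventually constant in $Q^-$. Its limit $F_Q$ is an embedding into $U_Q$ with $H(F_Q)\le7/2$. Put $f=J_{Q_0}^{-1}\circ F_{Q_0}$ on each $Q_0^-$, and $f(x)=x$ on the rest of $\Hn$. Since
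\begin{equation}\label{prisms}
f(Q_0^-)\subset Q_0\times(-d(Q_0),\infty),
\end{equation}
$f$ is quasiconformal in $\Hn$, and $f(x)\to\infty$ as $x\to\infty$.

Let $Q_0\supset\dots\supset Q_k$ be a chain of nodes. On $Q_k^-$ we have
\begin{equation}\label{chain}
F_{Q_0}=\Psi_{Q_1}\circ\dots\circ\Psi_{Q_k}\circ F_{Q_k}.
\end{equation}
The products of the factors $1-\eps_{Q_i}$ are at least $1/2$. So Lemma \ref{attach}(c) gives
\begin{equation}\label{lower}
\hgt F_{Q_0}\ge c\Sigma_{Q_k}-C\qquad\text{on }Q_k^-.
\end{equation}
The nodes are open in $\R^m$. By Lemma \ref{diverge}, it follows that $\hgt f(x)\to\infty$ as $x\to\xi$, for every $\xi\in E$.

Finally, let $\xi\in\R^m\setminus G_j$ for some $j$, and let $x=(y,t)$ satisfy $|y-\xi|<-t<1$. If $x$ lies in no $Q_0^-$, then $f(x)=x$. Otherwise let $Q_0\supset\dots\supset Q_k$ be all the nodes with $x\in Q_i^-$. Each of them satisfies $\dist(\xi,Q_i)\le d(Q_i)$. By \eqref{active}, those with $\Sigma_{Q_i}\ge j$ are not active. Thus \eqref{step} gives $\Sigma_{Q_k}\le j+C$. Also, $F_{Q_k}(x)=b_{Q_k}(x)$ has height at most $C$. Now \eqref{chain} and Lemma \ref{attach}(c) show that $\hgt F_{Q_0}(x)\le C(j+1)$. By \eqref{prisms}, $f$ is bounded in this truncated cone. The image of the corresponding radius of $\Bn$ meets $\R^m$ orthogonally at $\xi$, so $f$ is bounded on it.
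\end{proof}

\section{Proofs of Theorems \ref{interp} and \ref{nolimit}}

Both theorems follow by bending the image that we have just constructed. In this section $\eps$ is a small constant, chosen so that the tapers and pipes below have distortion at most $8/7$. The compositions then have distortion at most $4$. We pass from $\Bn$ to $\Hn$ by sending a point outside $E$ to $\infty$, and we take $G_j=\R^m$ for all $j$.

\begin{proof}[\bf Proof of Theorem \ref{interp}]
We may assume that $E\ne\emptyset$. To see that (2) implies (3), take $\Omega=\R^n\setminus\{0\}$ and $g(x)=\dist(x,E)e_1$. If (3) holds, then the constant is not a value of $f$ in $\Bn$. Send it to $\infty$ by a M\"obius transformation. Beurling's theorem then gives (1).

Assume (1), and regard $g$ as a mapping on $\overline\Hn$. After scaling, $E$ lies in a single cube $Q_0$. From now on we keep only the nodes that meet $E$, and we put $F_P^k=J_P$ in \eqref{recursion} for the others. Let $F$ be the resulting limit $F_{Q_0}$, extended by $J_{Q_0}$ to $\Hn$. The estimate \eqref{lower} is unchanged. Since $E$ is compact, $F$ agrees with a finite stage of the construction near each point of $\R^m\setminus E$. It therefore extends continuously to these points.

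Let $P=Q_k$ be a node of generation $k\ge1$. By Lemma \ref{attach}(b), the mapping $\Psi_{Q_1}\circ\dots\circ\Psi_{Q_k}$ takes the high part of $U_P$ onto a vertical column over a homothetic copy $Z_P$ of $S_P$. Put $Z_{Q_0}=\widehat Q_0$. The sets $\overline{Z_P}$ of the children of $Q$ are disjoint subsets of $Z_Q$. Each finite stage has bounded height. Hence there are numbers $T_k\ge k$ such that
\begin{equation}\label{high}
\hgt F(x)\ge T_k\quad\Longrightarrow\quad x\in P^-\text{ and }F(x)\in Z_P\times\R
\end{equation}
for some node $P$ of generation $k$.

Suppose that numbers $\tau_P\ge T_{k+1}$, strictly increasing along chains, are assigned to the nodes $P$ of each generation $k$. Put $X_{Q_0}=\overline{Z_{Q_0}}\times[0,\tau_{Q_0}]$, and $X_P=\overline{Z_P}\times[\tau_Q,\tau_P]$ when $P$ is a child of $Q$. Then \eqref{high} shows that
$$F(\Hn)\subset X:=\overline\Hn\cup\bigcup_PX_P .$$
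This union is closed and locally finite. We shall choose the numbers $\tau_P$ and embed $X$ in $\Omega$.

For each node $Q$ form a \emph{junction}. It consists of a downward cone with base $\overline{Z_Q}$ and of upward cones with bases $\overline{Z_P}$, one for each child $P$. The apexes lie on the vertical lines through the centers of the bases, at heights $\pm\operatorname{diam}(Z_Q)/\eps$. The upward cones are disjoint, because their bases are disjoint and star-shaped.

We also need an initial junction. Take the union of $\overline\Hn\cup\{\infty\}$ with such an upward cone over $\overline{Z_{Q_0}}$. Apply a sense-preserving M\"obius transformation whose pole lies far above the apex, so that the image is a ball with a spike on top. As in Step 1 of the proof of Lemma \ref{attach}, modify this transformation to be a similarity near the apex.

Let $x_P$ now denote the center of $P^-$. The paths $g([x_Q,x_P])$, where $P$ is a child of $Q$, lie in $\Omega$. They accumulate only at points of $g(E)\subset\partial\Omega$, so they form a locally finite family in $\Omega$. Choose distinct points of $\Omega$ within distance $2^{-k}$ of the points $g(x_P)$, where $k$ is the generation of $P$, and one more point for the initial junction. These points form a discrete subset of $\Omega$. Around them place homothetic copies of the junctions. We enclose the copies in disjoint closed rectangular blocks in $\Omega$, with diameters tending to zero and with the apexes on the top and bottom faces.

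Each node $P$ has one upward and one downward cone. Join their apexes by a smooth arc in $\Omega$ that is vertical near its ends and otherwise misses all the blocks. For a child $P$ of $Q$, follow $g([x_Q,x_P])$ closely and go around the blocks that it meets. Since $n\ge3$, the arcs can be taken simple and pairwise disjoint. By local finiteness, the largest distance from $g(Q^-)$ of a point of this arc can be made to tend to zero with the generation. The arcs then form a locally finite family in $\Omega$. So they have disjoint neighborhoods, which we take to shrink with the generation.

Define $\Theta$ on $\overline\Hn$ by the M\"obius transformation onto the ball of the initial junction. On $X_P$, first follow the upward cone of $P$ by a taper, until the section is very small. Then follow a pipe of constant radius along the arc, prolonged by the axes of the two cones, with the identity frame at both ends. Finally follow the downward cone of $P$ by a taper, up to its base. For a sufficiently small radius, this mapping is injective, has distortion at most $8/7$, and keeps the pipe in the chosen neighborhood. The required length of $X_P$ tends to infinity as the radius tends to zero. We can therefore choose the radii successively so that $\tau_P\ge T_{k+1}$. The pieces agree on the bases of the cones, and they define a continuous injection $\Theta:X\to\Omega$.

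The mapping $f=\Theta\circ F$ is quasiconformal. It has a limit at $\infty$ and at each point of $\R^m\setminus E$. Let $\xi\in E$ and let $P$ be a node that contains $\xi$. For $x$ close to $\xi$ we have $x\in P^-$, and $\hgt F(x)>\tau_P$ by \eqref{lower}. By \eqref{high}, $F(x)$ then lies in $X_{P'}$ for a proper descendant $P'$ of $P$. So the distance from $f(x)$ to $g(P^-)$ is bounded by a quantity that tends to zero with the generation of $P$. Since $g$ is continuous, $f(x)\to g(\xi)$ as $x\to\xi$. Thus $f$ has a limit at every boundary point, and (2) follows.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{nolimit}]
If such a mapping exists, then $E$ has capacity zero by Beurling's theorem.

Conversely, let $E\subset\R^m$ have capacity zero, and let $f:\Hn\to\R^n$ be the mapping constructed in Section 3. It satisfies \eqref{prisms}, and $\hgt f\to\infty$ at every point of $E$. Embed each prism $Q_0\times[0,\infty)$ in $Q_0\times[0,C)$ as follows. First narrow it by a taper. Then continue with a pipe along a smooth simple ray that spirals onto a circle. We can take the radius of the pipe to be $\eps$-Lipschitz and smaller than any given positive continuous function of the arc length. So the embedding can be made to have distortion at most $8/7$.

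Together with the identity on $\Hn$, these embeddings define a mapping $\Theta$, and $\Theta\circ f$ is quasiconformal with values in $\{t<C\}$. Along a path that ends at a point of $E$, the height of $f$ takes all large values. Hence $\Theta\circ f$ follows the whole tail of the spiral and has no limit. A M\"obius transformation of $\{t<C\}$ onto a ball completes the proof.
\end{proof}

\begin{thebibliography}{BSW}

\bibitem[AK]{AK} K. Astala and P. Koskela, $H^p$-theory for quasiconformal mappings, Pure Appl. Math. Q. 7 (2011), 19--50.

\bibitem[BSW]{BSW} M. de Berg, B. Speckmann and V. van der Weele, Treemaps with bounded aspect ratio, Comput. Geom. 47 (2014), 683--693.

\bibitem[Be]{Be} A. Beurling, Ensembles exceptionnels, Acta Math. 72 (1940), 1--13.

\bibitem[Bi]{Bi} C. J. Bishop, Boundary interpolation sets for conformal maps, Bull. London Math. Soc. 38 (2006), 607--616.

\bibitem[BKR]{BKR} M. Bonk, P. Koskela and S. Rohde, Conformal metrics on the unit ball in Euclidean space, Proc. London Math. Soc. (3) 77 (1998), 635--664.

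\bibitem[GV]{GV} F. W. Gehring and J. V\"ais\"al\"a, The coefficients of quasiconformality of domains in space, Acta Math. 114 (1965), 1--70.

\bibitem[He]{He} J. Heinonen, The boundary absolute continuity of quasiconformal mappings II, Rev. Mat. Iberoamericana 12 (1996), 697--725.

\bibitem[HKM]{HKM} J. Heinonen, T. Kilpel\"ainen and O. Martio, Nonlinear Potential Theory of Degenerate Elliptic Equations, Oxford University Press, 1993.

\bibitem[Ki]{Ki} T. Kilpel\"ainen, Singular solutions to $p$-Laplacian type equations, Ark. Mat. 37 (1999), 275--289.

\bibitem[KM]{KM} T. Kilpel\"ainen and J. Mal\'y, The Wiener test and potential estimates for quasilinear elliptic equations, Acta Math. 172 (1994), 137--161.

\bibitem[KB]{KB} A. N. Kolmogorov and Ya. M. Barzdin, On the realization of networks in three-dimensional space, Problemy Kibernet. 19 (1967), 261--268.

\bibitem[V1]{V1} J. V\"ais\"al\"a, Lectures on $n$-Dimensional Quasiconformal Mappings, Lecture Notes in Math. 229, Springer, 1971.

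\bibitem[V2]{V2} J. V\"ais\"al\"a, Quasiconformal maps and positive boundary measure, Analysis 9 (1989), 205--216.

\bibitem[Vu]{Vu} M. Vuorinen, Conformal Geometry and Quasiregular Mappings, Lecture Notes in Math. 1319, Springer, 1988.

\bibitem[Z]{Z} M. Zinsmeister, A distortion theorem for quasiconformal mappings, Bull. Soc. Math. France 114 (1986), 123--133.

\end{thebibliography}

\end{document}
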